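\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dp}{\mathsf{D}}
\newcommand{\kso}{\kappa_{\mathrm{so}}}
\newcommand{\ks}{\kappa_{\mathrm{s}}}

\begin{document}
\title{The Weak-Localization Magnetoconductivity\\ of the Wegner Orbital Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
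\maketitle

\begin{abstract}
We prove the Hikami--Larkin--Nagaoka formula for the magnetoconductivity of a disordered two-dimensional metal, starting from a microscopic Hamiltonian. The model is Wegner's $N$-orbital model in a uniform magnetic field, with spin--orbit and spin-flip scattering. The sample size and the phase-coherence length may grow as arbitrary fixed powers of $N$. The proof expands the Kubo conductivity in $1/N$ by Gaussian integration by parts and shows that the coefficients are at most polylogarithmic in the volume. The formula holds for individual samples and covers the crossover from weak localization to antilocalization. In three dimensions we obtain Kawabata's formula in a polynomial range of fields.
\end{abstract}

\section{Introduction}
A weak magnetic field changes the conductivity of a disordered metal film by an amount of order $e^2/\hbar$, whatever the material. The accepted explanation is that a closed diffusive path interferes with its time reversal and that the field destroys this interference. The effect is the standard way to measure phase-coherence and spin--orbit times \cite{Berg,AM}.

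The quantitative theory dates from 1980. Hikami, Larkin, and Nagaoka \cite{HLN} and Altshuler, Khmel'nitzkii, Larkin, and Lee \cite{AKLL} expressed the change in two dimensions through the digamma function. It was also found in \cite{HLN} that spin--orbit scattering reverses its sign. Kawabata \cite{Kaw} treated three dimensions. These derivations sum a selected class of diagrams and do not bound the others. Wegner \cite{Weg} had introduced a model with $N$ orbitals per site, in which such diagrams are organized by a formal expansion in $1/N$ \cite{OW}.

Rigorous work on transport has concentrated on the leading, diffusive order. Khorunzhy and Pastur \cite{KP} analyzed the limit $N=\infty$. Quantum diffusion was derived for the Anderson model in a weak-coupling limit in \cite{ESY} and for band matrices in \cite{EK}. Following Yau and Yin \cite{YY}, Dubova, Yang, Yau, and Yin \cite{DYYY2,DYYY3} established the diffusion profile of complex Gaussian block band matrices in $d\ge2$, when the block size is an arbitrarily small power of the volume. Recent preprints reach exponentially large scales in two dimensions \cite{LY} and fixed weak disorder in the three-dimensional Anderson model \cite{A3}. The interference effect is smaller than the diffusive term by a factor $1/N$, and it disappears at this order for complex Gaussian entries, which break time reversal. To our knowledge, the formulas of \cite{HLN,AKLL,Kaw} have not been proved for any random Hamiltonian.

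In this paper we prove them for Wegner's model. The magnetic length and the phase-coherence length diverge together, and $N$ need only be a small power of these lengths.

\subsection{Contribution and outline}
Our main result is that, in two dimensions and in units of $e^2/\hbar$,
\begin{equation}\label{eq:intro}
\sigma(B)-\sigma(0)=\frac1{2\pi^2}\left[\frac32F\Big(\frac{\Gamma_1}{4DB}\Big)-\frac12F\Big(\frac{\Gamma_0}{4DB}\Big)\right]+o(1),
\qquad F(x)=\psi\Big(\frac12+x\Big)-\log x .
\end{equation}
Here $\psi$ is the digamma function, $D$ is the diffusion constant, and $\Gamma_0,\Gamma_1$ are the singlet and triplet relaxation rates.

The conductivity is of order $N$, so \eqref{eq:intro} requires it to relative accuracy $o(1/N)$. At fixed volume and fixed spectral resolution, a $1/N$ correction can be computed by standard Gaussian calculus, as in \cite{Sch}. The difficulty is that the usual error bounds grow like powers of the phase-coherence length. We remove these powers in two ways. Charge conservation puts the equations for products of resolvents in divergence form. A point reflection then cancels the local terms that would otherwise be summed over a whole coherence volume.

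The resolvent loops we use are those of \cite{YY}, extended to include spin and time reversal. The idea of iterating an integration by parts against second differences of a Green function, which are summable up to a logarithm, comes from the low-temperature expansions of spin systems in \cite{BFLLS,GO}. The description of the interference term by closed paths is classical in physics \cite{AM}.

Section~\ref{sec:model} defines the model and Section~\ref{sec:main} states the results. Appendices~\ref{app:walk} and~\ref{app:main} deduce \eqref{eq:intro} from a two-term expansion of the conductivity. That expansion is proved in Appendices~\ref{app:tools}--\ref{app:add}.

\subsection*{Notation and definitions}
Let $d\in\{2,3\}$ and $\TT=(\Z/L\Z)^d$ with $L\ge10$. We write $|x|$ for the graph distance from $x$ to $0$, and $[x]=1+|x|$. An operator $Y$ on $\mathbb C^{\TT}\otimes\mathbb C^2\otimes\mathbb C^N$ has blocks $Y_{xy}$ of size $2N$, and $\Pi_x$ is the projection on site $x$. For a block we put $\av{Y}=\Tr Y/(2N)$. For a scalar matrix $M$ indexed by $\TT$ we put $\tr M=L^{-d}\Tr M$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$.

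The Pauli matrices $\tau_1,\tau_2,\tau_3$ and $\tau_0=1$ act on $\mathbb C^2$. We define $Y^{[\nu]}=\tau_\nu\tau_2Y^{\sf T}\tau_2\tau_\nu$, so that $Y^{[0]}$ is the time reversal of $Y$. Each map $Y\mapsto Y^{[\nu]}$ is an involution that reverses products and preserves traces and norms.

We write $a\lesssim b$ for $|a|\le C(\log L)^Cb$. For a random variable $Y$, we write $Y\prec b$ if, for all $\delta,p>0$, we have $\Pr[|Y|>N^\delta b]\le N^{-p}$ for all large $N$, uniformly in the parameters.

\section{Model and problem statement}\label{sec:model}
Fix $0<D\le1/(4d)$. Let $s_{xy}=D$ for neighboring sites, $s_{xx}=1-2dD$, and $s_{xy}=0$ otherwise. A uniform field $B\in(4\pi/L)\Z$ is described by
\[
A_{xy}=\tfrac B2(x_1y_2-x_2y_1),
\]
which is well defined on $\TT$ modulo $2\pi$. The strengths of spin--orbit and spin-flip scattering are $\kso,\ks\in[0,1/4]$. For $a=1,2,3$, put
\[
u_0=\sqrt{1-\kso-\ks}\,\tau_0,\qquad u_a=\ii\sqrt{\kso/3}\,\tau_a,\qquad u_{3+a}=\sqrt{\ks/3}\,\tau_a .
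\]
Then $u_\alpha^*=\zeta_\alpha u_\alpha$ with $\zeta_\alpha=\pm1$, and $u_\alpha u_\alpha^*=\varpi_\alpha\tau_0$ with $\sum_\alpha\varpi_\alpha=1$.

\begin{definition}[Hamiltonian]
Let $W^0,\dots,W^6$ be independent real matrices on $\mathbb C^\TT\otimes\mathbb C^N$ with i.i.d.\ $\mathcal N(0,1/N)$ entries, and let $X^\alpha=(W^\alpha+\zeta_\alpha(W^\alpha)^{\sf T})/\sqrt2$. The Hamiltonian is the Hermitian operator
\begin{equation}\label{eq:H}
H_{xy}=\sqrt{s_{xy}}\,\ee^{\ii A_{xy}}\sum_{\alpha=0}^6u_\alpha\otimes X^\alpha_{xy}.
\end{equation}
\end{definition}

For $B=\kso=\ks=0$, this is two copies of Wegner's real symmetric model. At $B=0$, the spin--orbit terms preserve time reversal and the spin-flip terms break it.

Let $v_{xy}=\pm1$ if $y=x\pm e_1$, and $v_{xy}=0$ otherwise. The current in the first direction is $J_{xy}=\ii v_{xy}H_{xy}$.

\begin{definition}[Conductivity]
For $z=E+\ii\eta$ and $G(z)=(H-z)^{-1}$, the Kubo--Greenwood conductivity in units of $e^2/\hbar$ is
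\begin{equation}\label{eq:sigma}
\sigma(B)=\frac1{\pi L^d}\Tr\big[J\,\im G(z)\,J\,\im G(z)\big].
\end{equation}
\end{definition}

We fix an energy $E\in(-2,2)$ and an arbitrarily large number $\mathfrak c$. The parameters are called \emph{admissible} if
\begin{equation}\label{eq:adm}
L\le N^{\mathfrak c},\qquad 1/L\le\eta\le1 .
\end{equation}
Constants may depend on $E,D,\mathfrak c$, but not on $N,L,\eta,B,\kso,\ks$.

Let $m=m(z)$ be the solution of $m^2+zm+1=0$ with $|m|<1$. The resolution $\eta$ plays the role of dephasing, with rate $\gamma=\eta/\im m$ per collision. One has $|m|^2=1/(1+\gamma)$ and $\gamma\asymp\eta$. The singlet channel $\nu=0$ and the triplet channels $\nu=1,2,3$ are described by
\[
\epsilon_0=-1,\quad\lambda_0=1-2\ks,\qquad\quad
\epsilon_\nu=1,\quad\lambda_\nu=1-\tfrac43\kso-\tfrac23\ks\quad(\nu\ge1),
\]
and their relaxation rates are $\Gamma_\nu=\gamma+1-\lambda_\nu$.

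The problem is to find $\sigma(B)-\sigma(0)$ when $B$ tends to zero with the ratios $\Gamma_\nu/B$ held fixed.

\section{Main result}\label{sec:main}
We first give the conductivity up to an additive error that tends to zero. Define the scalar matrices
\[
(S_q)_{xy}=s_{xy}\ee^{\ii qA_{xy}},\qquad V_{xy}=\ii v_{xy}(S_2)_{xy},\qquad U_{xy}=v_{xy}^2(S_2)_{xy}.
\]
For $z_1,z_2\in\{z,\bar z\}$ and $m_j=m(z_j)$, the \emph{Cooperons} are
\[
\Cc^\nu_{jl}=m_jm_l\,(1-\lambda_\nu m_jm_lS_2)^{-1}.
\]
Let
\begin{equation}\label{eq:k1}
k_1(z_1,z_2)=\sum_{\nu=0}^3\epsilon_\nu\lambda_\nu\bigg\{-\tr(U\Cc^\nu_{12})
+\sum_{j=1}^2\Big[\frac{2Dm_1m_2}{1-m_j^2}\tr(S_2\Cc^\nu_{jj})+\lambda_\nu\tr(V\Cc^\nu_{12}V\Cc^\nu_{jj})\Big]\bigg\}
\end{equation}
and $\sigma_1(B)=\frac1{2\pi}\re[k_1(z,\bar z)-k_1(z,z)]$.

\begin{theorem}\label{thm:exp}
For all admissible parameters,
\begin{equation}\label{eq:exp}
\Big|\E\sigma(B)-\frac{4DN}\pi(\im m)^2-\sigma_1(B)\Big|\le\frac{C(\log N)^C}N,
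\qquad \Var\sigma(B)\le\frac C{L^d\eta^6}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:exp}.
\end{IEEEproof}

The term of order $N$ is the Drude conductivity, and it does not depend on $B$. To describe the field dependence of $\sigma_1$, put
\[
F_d(x)=\int_0^\infty(\pi u)^{1-d/2}\Big(\frac1u-\frac1{2\sinh(u/2)}\Big)\ee^{-xu}\,du,\qquad F_d(\infty)=0 .
\]

\begin{theorem}\label{thm:main}
Consider a sequence of admissible parameters with $L\ge\eta^{-4}$, $0<B\to0$, and
\[
\frac{\Gamma_\nu}{4DB}\to\mathsf x_\nu\in(0,\infty],\qquad\nu=0,1 .
\]
If $d=3$, assume also that $B\ge N^{-2+\delta}$ for some $\delta>0$; the value $\mathsf x_\nu=0$ is then allowed. Then, in mean square,
\begin{equation}\label{eq:main}
B^{1-d/2}\big(\sigma(B)-\sigma(0)\big)\longrightarrow\frac{3F_d(\mathsf x_1)-F_d(\mathsf x_0)}{4\pi^2}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:main}.
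\end{IEEEproof}

\begin{remark}[Closed forms]
The standard integral representation of $\psi$ gives $F_2(x)=\psi(\frac12+x)-\log x$. Thus \eqref{eq:main} is the Hikami--Larkin--Nagaoka formula \eqref{eq:intro}, with
\[
\Gamma_0=\gamma+2\ks,\qquad\Gamma_1=\gamma+\tfrac43\kso+\tfrac23\ks .
\]
Expanding $1/\sinh$ in exponentials gives Kawabata's function
\[
F_3(x)=\sum_{n\ge0}\Big[2\sqrt{n+1+x}-2\sqrt{n+x}-\big(n+\tfrac12+x\big)^{-1/2}\Big],\qquad F_3(0)=0.6049\ldots
\]
The energy and the hopping strength enter only through the ratios $\mathsf x_\nu$.
\end{remark}

\begin{remark}[Sign of the effect]
The function $F_d$ is positive on $(0,\infty)$. Without spin scattering, the limit is $F_d(\mathsf x_0)/(2\pi^2)$, so the field raises the conductivity. With strong spin--orbit scattering ($\mathsf x_1=\infty$), the limit is $-F_d(\mathsf x_0)/(4\pi^2)$. The effect then has the opposite sign and half the size.
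\end{remark}

\begin{remark}[Range of validity]
In two dimensions, one may take $B$ and $\eta$ of order $N^{-p}$ for any fixed $p>0$. The condition $L\ge\eta^{-4}$ ensures self-averaging and is not optimized. We do not treat bounded $N$. As in the usual statement of the formula, the dephasing rate is a parameter and is not derived from inelastic collisions.
\end{remark}

\section{Summary and directions for future work}
We have derived the weak-localization magnetoconductivity, with its dependence on spin scattering, from a random Hamiltonian on all polynomial scales. The proof rests on a $1/N$ expansion with polylogarithmic coefficients.

Heuristically, the two-dimensional formula should hold as long as $\log(1/\eta)$ is much smaller than $N$. Reaching that range would require control of high orders of the expansion. In three dimensions, removing the lower bound on $B$ would require the field dependence of the higher coefficients. Aharonov--Bohm geometries need a further idea, since the flux breaks the reflection symmetry that we use.

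\appendices
\section{Auxiliary results on closed walks}\label{app:walk}
Since $s_{xx}\ge1/2$, we have $0\le S_q\le1$, and $2S_0-1$ is a stochastic matrix. If $|\omega|\le1$ and $|1-\omega|\ge c$, then $|2-\omega|^2\ge1+c^2$. Hence
\begin{equation}\label{eq:hard}
(1-\omega S_q)^{-1}=\frac2{2-\omega}\sum_{n\ge0}\Big(\frac\omega{2-\omega}\Big)^n(2S_q-1)^n
\end{equation}
converges at a uniform geometric rate, both on $\ell^2$ and on $\ell^\infty$. Because $|E|<2$, this applies to $\omega=\lambda m^2$, uniformly in $\lambda\in[0,1]$ and $\eta>0$.

Let $Z$ be the walk on $\Z^d$ with transition probabilities $s$, started at $0$, and let $p_t$ be the law of $Z_t$. The local limit theorem \cite{LL} states that
\[
(4\pi Dt)^{d/2}p_t(x)-\exp\big(-\textstyle\sum_ix_i^2/(4Dt)\big)\to0
\]
uniformly in $x$. Moreover $p_t\le C(1+t)^{-d/2}$, and the same bound holds on $\TT$ for $t\le L^2$.

Let $\Ac_n=\frac12\sum_{j<n}Z_j\times Z_{j+1}$ be the signed area swept in the first two coordinates. It is a martingale with $\E\Ac_n^2\le n^2$. This remains true for any walk with independent symmetric steps of length at most one. For $t<L$,
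\begin{equation}\label{eq:q}
\tr S_0^t-\tr S_2^t=\mathsf q_t:=\E\big[1-\cos(2B\Ac_t);\,Z_t=0\big].
\end{equation}
The limit below is a lattice version of L\'evy's area formula; see \cite{BCBC} for the simple random walk.

\begin{lemma}[Flux through a closed walk]\label{lem:area}
For $t\ge1$ we have $0\le\mathsf q_t\le Ct^{-d/2}\min(1,B^2t^2)$. If $t\to\infty$ and $4DBt\to u>0$, then
\[
(4\pi Dt)^{d/2}\mathsf q_t\to1-\frac{u/2}{\sinh(u/2)} .
\]
\end{lemma}
\begin{IEEEproof}
For $n\le2t/3$,
\[
\E[\Ac_n^2\mid Z_t=0]=\frac{\E[\Ac_n^2\,p_{t-n}(Z_n)]}{p_t(0)}\le Cn^2 .
\]
By time reversal, the same bound holds for $\Ac_t-\Ac_{t-n}$. Splitting the walk at its midpoint gives the first claim.

Now fix $\theta<1$ and let $n=\lfloor\theta t\rfloor$. The pair $(Z_n/\sqrt{2Dt},\Ac_n/(2Dt))$ converges in law to standard Brownian motion and its area at time $\theta$ \cite[Thm.~2.2]{KPr}. Conditioning on $Z_t=0$ inserts the density $p_{t-n}(Z_n)/p_t(0)$. By the local limit theorem, the conditional law of $\Ac_n/(2Dt)$ therefore converges to that of the area swept by a Brownian bridge up to time $\theta$. The rest of the area contributes $O(1-\theta)$ in $L^2$, by the bound above.

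Letting $\theta\uparrow1$ shows that $\Ac_t/(2Dt)$, given $Z_t=0$, converges to the area of the standard planar bridge. Its characteristic function is $(u/2)/\sinh(u/2)$ \cite{Levy}.
\end{IEEEproof}

\begin{lemma}[Reduction to return amplitudes]\label{lem:rem}
Let $\rho_\nu=\lambda_\nu/(1+\gamma)$, and define $\mathcal E$ by
\[
\sigma_1(B)=-\frac D\pi\sum_\nu\epsilon_\nu\sum_{t\ge0}\rho_\nu^{t+1}\tr S_2^t+\mathcal E(B).
\]
For all small $B>0$, we have $|\mathcal E(B)-\mathcal E(0)|\le CB^{2d/(d+6)}$.
\end{lemma}
\begin{IEEEproof}
Call a Cooperon \emph{soft} if its two spectral parameters are conjugate, and \emph{hard} if they are equal. A soft Cooperon equals $|m|^2\sum_t\rho_\nu^tS_2^t$. A hard one is bounded and has the expansion \eqref{eq:hard}.

The displayed series is the contribution of $-\tr(U\Cc^\nu_{12})$ at $(z,\bar z)$ with $U$ replaced by $2D$. So $\mathcal E$ is a combination, with bounded coefficients independent of $B$, of the traces
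\[
\tr\big((2D-U)\Cc_{\rm soft}\big),\qquad\tr(V\Cc_{\rm soft}V\Cc_{\rm hard}),
\]
and of traces in which all Cooperons are hard.

Let $\mathsf T$ be the unitary shift $(\mathsf Tf)(x)=\ee^{2\ii A_{x,x+e_1}}f(x+e_1)$. Then $U=D(\mathsf T+\mathsf T^*)$ and $V=\ii D(\mathsf T-\mathsf T^*)$. It follows that
\[
0\le2D-U\le1-S_2,\qquad V^2\le4D(2D-U).
\]
For every integer $T\ge0$ and every matrix $Y$, we obtain
\[
\sum_{t\ge T}\Big(\tr((2D-U)S_2^t)+|\tr(VS_2^tVY)|\Big)
\le C(1+\|Y\|)\sum_{t\ge T}\tr((1-S_2)S_2^t)\le C(1+\|Y\|)\tr S_0^T .
\]
Take $T=\lceil B^{-4/(d+6)}\rceil$. Since $B\ge4\pi/L$, we have $2T+2<L$. Truncating every Cooperon series after $T$ terms then changes $\mathcal E(B)$ and $\mathcal E(0)$ by $O(T^{-d/2})$.

What remains is a combination of traces of words of length at most $2T+2$ in $S_2$, $2S_2-1$, $U$, and $V$. The absolute values of the coefficients sum to $O(T)$. Each trace is a sum of $\ee^{2\ii B\Ac}$ over closed walks, with weights dominated by the law of a walk with independent symmetric steps. It is even in $B$, by the reflection $x_2\mapsto-x_2$. It therefore differs from its value at $B=0$ by $O(B^2T^2)$. The total error is $O(B^2T^3+T^{-d/2})$, as claimed.
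\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}
Since $B\ge4\pi/L$, both $L$ and $N$ tend to infinity. By Theorem~\ref{thm:exp}, the standard deviation of the left side of \eqref{eq:main} is
\[
O\big(B^{1-d/2}L^{-d/2}\eta^{-3}\big)=O(L^{-1/4}).
\]
The error in the mean in \eqref{eq:exp} is $o(B^{d/2-1})$; for $d=3$ this uses $B\ge N^{-2+\delta}$. The error in Lemma~\ref{lem:rem} is also $o(B^{d/2-1})$.

We have $\rho_\nu=1-\Gamma_\nu/(1+\gamma)\le\ee^{-c\Gamma_\nu}$ and $\eta L\ge L^{3/4}$. The terms with $t\ge L$ in the series of Lemma~\ref{lem:rem} are thus smaller than any power of $1/L$. By \eqref{eq:q}, it remains to find the limit of
\begin{equation}\label{eq:sum}
\frac D\pi B^{1-d/2}\sum_{t<L}\rho_\nu^{t+1}\mathsf q_t .
\end{equation}

Put $u=4DBt$ and write \eqref{eq:sum} as the integral of a step function of $u$. By Lemma~\ref{lem:area}, this function is at most
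\[
Cu^{-d/2}\min(1,u^2)\,\ee^{-c\Gamma_\nu u/B}.
\]
Along the sequence, this has an integrable majorant if $\mathsf x_\nu>0$ or $d=3$.

If $\mathsf x_\nu=\infty$, the integrand tends to zero. Otherwise $\rho_\nu^{t+1}\to\ee^{-\mathsf x_\nu u}$, and the integrand tends to
\[
\frac1{4\pi}(\pi u)^{-d/2}\Big(1-\frac{u/2}{\sinh(u/2)}\Big)\ee^{-\mathsf x_\nu u}.
\]
Hence \eqref{eq:sum} tends to $F_d(\mathsf x_\nu)/(4\pi^2)$. Summing over $\nu$ with the signs $\epsilon_\nu$ proves \eqref{eq:main}. \hfill\IEEEQED

\section{Gaussian tools and related results}\label{app:tools}
We use two facts about a standard real Gaussian vector $\mathsf g$ \cite[Sec.~2.1]{PS}. For smooth $f$ of polynomial growth together with its derivatives,
\[
\E[\mathsf g_if]=\E[\partial_if],\qquad\Var f\le\E|\nabla f|^2 .
\]
The first identity amounts to replacing a Gaussian factor by an independent copy and differentiating everything else in the direction of that copy. We mark the copy by a tilde. The second gives
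\begin{equation}\label{eq:poinc}
\Var f\le\frac CN\,\E\|Y\|_2^2\qquad\text{if }df=\Tr(Y\,dH).
\end{equation}
The same holds with $dJ$ or $dH^{[\nu]}$ in place of $dH$.

For a deterministic $N\times N$ matrix $Y$,
\begin{equation}\label{eq:covX}
\E\big[X^\alpha_{ab}YX^\alpha_{a'b'}\big]=\zeta_\alpha\delta_{ab'}\delta_{ba'}\frac{\Tr Y}N+\delta_{aa'}\delta_{bb'}\frac{Y^{\sf T}}N .
\end{equation}
We call these the \emph{direct} and the \emph{crossed} pairing.

\begin{lemma}[Covariances]\label{lem:cov}
For a deterministic block $Y$,
\begin{align}
\E[H_{ab}YH_{a'b'}]&=\delta_{ab'}\delta_{ba'}s_{ab}\Lambda(Y)
+\delta_{aa'}\delta_{bb'}\frac{(S_2)_{ab}}{2N}\sum_\nu\epsilon_\nu\lambda_\nu Y^{[\nu]},\label{eq:covH}\\
\E[H_{ab}Y(H^{[\nu]})_{a'b'}]&=\delta_{ab'}\delta_{ba'}(S_2)_{ab}\Lambda_\nu(Y)+O(\|Y\|/N).\label{eq:covHT}
\end{align}
Here $\Lambda(Y)=\sum_\mu\theta_\mu\av{\tau_\mu Y}\tau_\mu$ and $\Lambda_\nu(Y)=\sum_\mu\theta_{\nu\mu}\av{\tau_\mu Y}\tau_\mu$, with $\theta_\mu,\theta_{\nu\mu}\in[0,1]$, $\theta_0=1$, and $\theta_{\nu0}=\lambda_\nu$.
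\end{lemma}
\begin{IEEEproof}
Apply \eqref{eq:covX} to $Y=\tau_\mu\otimes Y'$. The direct pairings give $\sum_\alpha u_\alpha\tau_\mu u_\alpha^*$ and $\sum_\alpha u_\alpha\tau_\mu u_\alpha^{[\nu]}$. Both equal $\tau_\mu\sum_\alpha\pm\varpi_\alpha$, with a plus sign at $\alpha=0$, and $\varpi_0\ge1/2$. For $\mu=0$ the two sums are $1$ and $\lambda_\nu$.

The crossed pairing in \eqref{eq:covH} requires
\[
\sum_\alpha u_\alpha\tau_\mu u_\alpha=\tfrac12\sum_\nu\epsilon_\nu\lambda_\nu\tau_\mu^{[\nu]} .
\]
Both sides equal $1-2\kso$ for $\mu=0$, and $(1-\frac23\kso-\frac43\ks)\tau_\mu$ otherwise.
\end{IEEEproof}

\subsection{Loops}
Put $H^+=H$ and $H^-=H^{[0]}$. Then $H^\varepsilon$ has the form \eqref{eq:H}, with $A$ replaced by $\varepsilon A$ and $u_\alpha$ replaced by $u^\varepsilon_\alpha$. Here $u_\alpha^-=-u_\alpha$ for $\alpha\ge4$, and $u_\alpha^\varepsilon=u_\alpha$ in all other cases. A \emph{resolvent of sign $\varepsilon$} is one of $(H^\varepsilon-z)^{-1}$ and $(H^\varepsilon-\bar z)^{-1}$.

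\begin{definition}[Loops, terms, and rank]
A \emph{long loop} of length $n\ge2$ is
\[
\av{\tau_{\mu_1}(G_1)_{x_1x_2}\tau_{\mu_2}(G_2)_{x_2x_3}\cdots\tau_{\mu_n}(G_n)_{x_nx_1}},
\]
where the $G_i$ are resolvents. A \emph{short loop} is $\av{\tau_\mu(G-m)_{xx}}$, with $m$ taken at the spectral parameter of $G$. A \emph{term} is $K=N^{-j}\E[\text{product of loops}]$ with $j\ge0$. It is regarded as a function of its \emph{vertices} $x_i$, which are separate variables. Its \emph{rank} is
\[
h(K)=4j+2\,\#\{\text{short loops}\}-\sum_{\text{long loops}}(2n-3).
\]
\end{definition}

A vertex between an incoming resolvent of sign $\varepsilon_1$ and an outgoing one of sign $\varepsilon_2$ has \emph{charge} $q=\varepsilon_2-\varepsilon_1$. It is \emph{soft} if the two spectral parameters differ, and \emph{hard} otherwise. We allow a term to carry extra variables of charge zero on which it does not depend.

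In a variable of charge $q$, the gradient along a unit vector $e$ is
\[
\nabla^ef(x)=\ee^{\ii qA_{x,x+e}}f(x+e)-f(x).
\]
Given two marked vertices of charges $q'$ and $q''$, and neighboring sites $a,b$, the \emph{pair difference} is
\begin{equation}\label{eq:D}
\Dp K(a,b)=\ee^{\ii q''A_{ab}}K(a,b)-\ee^{\ii q'A_{ab}}K(b,a)=\big(\nabla_2^{b-a}K-\nabla_1^{b-a}K\big)(a,a).
\end{equation}
Up to sign, a gradient is a pair difference in which the second variable is an extra one.

For an isometry $\iota x=\pm x+a$ of $\TT$, we have $A_{\iota x,\iota y}=A_{xy}+\chi(x)-\chi(y)$ with $\chi(x)=\pm A_{xa}$. The law of the $X^\alpha$ is invariant under $\iota$, so
\begin{equation}\label{eq:sym}
K(\iota x_1,\iota x_2,\dots)=\ee^{\ii\sum_iq_i\chi(x_i)}K(x_1,x_2,\dots).
\end{equation}

\subsection{Propagators}
For $\lambda\in[0,1]$, the \emph{propagators} are
\[
\Theta=(1+\gamma-\lambda S_q)^{-1}\quad\text{(soft)},\qquad\Theta=(1-\lambda m^2S_q)^{-1}\quad\text{(hard)},
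\]
where $m$ may be conjugated. Put $\beta=1-\lambda$ in the soft case and $\beta=1$ in the hard case. The kernel $\Theta(x,y)$ satisfies \eqref{eq:sym} with charges $q$ and $-q$.

\begin{lemma}[Propagator bounds]\label{lem:prop}
For admissible parameters,
\begin{gather*}
\Theta(x,y)\lesssim1,\qquad|\nabla_x\Theta|+|\nabla_y\Theta|\lesssim[x-y]^{1-d},\qquad\nabla_x\nabla_y\Theta\lesssim[x-y]^{-d},\\
\beta\sum_y\big(|\Theta(x,y)|+[x-y]\,|\nabla_x\Theta(x,y)|\big)\lesssim1 .
\end{gather*}
\end{lemma}
\begin{IEEEproof}
Hard propagators decay exponentially by \eqref{eq:hard}. A soft one equals $\sum_t\lambda^t(1+\gamma)^{-t-1}S_q^t$. Since $\gamma\ge1/L$, the terms with $t>L^2$ contribute $O(\ee^{-cL})$.

Let $t\le L^2$. We have $\|S_q^t(x,\cdot)\|_{\ell^2}^2\le C(1+t)^{-d/2}$. By translation covariance, $\|\nabla_xS_q^t(x,\cdot)\|_{\ell^2}$ does not depend on $x$. Averaging over $x$ and using $D\nabla^*\nabla\le1-S_q$ gives
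\[
\|\nabla_xS_q^t(x,\cdot)\|_{\ell^2}^2\le\frac1D\tr\big((1-S_q)S_q^{2t}\big)\le\frac{\tr S_q^t}{D(1+t)}\le C(1+t)^{-1-d/2}.
\]
Split $t$ into two halves and apply the Cauchy--Schwarz inequality. With $j\le2$ gradients, at most one in each variable, we get
\[
|\nabla^jS_q^t(x,y)|\le C(1+t)^{-(d+j)/2}.
\]
For $|x-y|\ge\sqrt{1+t}\,\log L$, these entries are $O(\ee^{-c\log^2L})$, by $|S_q^t(x,y)|\le S_0^t(x,y)$ and Hoeffding's inequality.

Summing over $t$ proves the pointwise bounds. The same estimates give
\[
\sum_y\big(|S_q^t(x,y)|+[x-y]\,|\nabla_xS_q^t(x,y)|\big)\lesssim1 ,
\]
and the last bound follows from $(1-\lambda)\sum_t\lambda^t\le1$.
\end{IEEEproof}

\subsection{The loop equation}
Let $\tau$ be a Pauli matrix or the identity. Suppose that the block
\begin{equation}\label{eq:ins}
\sqrt{s_{ab}}\,\ee^{\ii\varepsilon_2A_{ab}}\,\tau u_\alpha^{\varepsilon_2}\otimes X^\alpha_{ab}
\end{equation}
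stands in a product of traces. Its left neighbor is a resolvent of sign $\varepsilon_1$ ending at $a$, and its right neighbor is a resolvent of sign $\varepsilon_2$ starting at $b$.

Integrate this block by parts. The derivative $-G\tilde H^\varepsilon G$ cuts one resolvent in two, and $\tilde H^\varepsilon$ is paired with \eqref{eq:ins} by \eqref{eq:covX}. There are three cases:
\begin{itemize}
\item A direct pairing within the same trace splits that trace in two.
\item A crossed pairing within the same trace reverses a part of it and gives a factor $1/N$.
\item Either pairing with another trace joins the two traces and gives a factor $1/N^2$.
\end{itemize}
The results are again combinations of products of traces of the same kind. Indeed, every linear map on $2\times2$ matrices is a combination of the maps $Y\mapsto\Tr(\tau_\mu Y)\tau_{\mu'}$, and also of the maps $Y\mapsto\tau_\mu Y^{[0]}\tau_{\mu'}$. Time reversal turns a string of resolvents into the reversed string with opposite signs, and it preserves charges.

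In each case, \eqref{eq:ins} is replaced by two vertices at $a$ and $b$, whose charges satisfy $q'+q''=\varepsilon_2-\varepsilon_1$. The direct pairing has phase $\ee^{\ii(\varepsilon_2-\varepsilon)A_{ab}}$ and $q''=\varepsilon_2-\varepsilon$. The crossed pairing has phase $\ee^{\ii(\varepsilon_2+\varepsilon)A_{ab}}$ and $q''=\varepsilon_2+\varepsilon$. We write any trace with a single resolvent as a constant plus a short loop. The expectation then becomes a finite combination of expressions
\begin{equation}\label{eq:cut}
\varpi_\alpha\,s_{ab}\,\ee^{\ii q''A_{ab}}K'(a,b),
\end{equation}
where $K'$ is a term. The coefficients are bounded and do not depend on $N$ or on any position.

\begin{lemma}[Loop equation]\label{lem:loop}
Let $K$ be a term with a marked vertex $x$ of charge $q$. There is a propagator $\Theta$ of charge $q$ such that $K$ is a finite combination of expressions of the following kinds:
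\begin{enumerate}
\item[(I)] $\Theta(x,x_l)\,K'$, where $x_l$ is another vertex of $K$;
\item[(II)] $\sum_a\nabla_a^e\Theta(x,a)\,\Dp K'(a,a+e)$, where $|e|=1$;
\item[(III)] $\beta\sum_a\Theta(x,a)\,\phi(a)\,K'(a,a+e)$, where $|e|\le1$ and $\phi(a)$ is a phase.
\end{enumerate}
The coefficients are bounded and independent of $N$ and of the positions. Each $K'$ is a term that does not involve $x$, and $h(K')>h(K)$. The other vertices keep their charges, except that $x_l$ acquires the charge $q_l+q$ in (I).
\end{lemma}
\begin{IEEEproof}
First let the vertex belong to a long loop, where it appears as $G_1\Pi_x\tau G_2$. Let $\varepsilon_j$, $z_j$, $m_j$ be the data of $G_j$. Define signs $\pi_\alpha$ by $u_\alpha^{\varepsilon_1}\tau=\pi_\alpha\tau u_\alpha^{\varepsilon_2}$, and put $\lambda=\sum_\alpha\pi_\alpha\varpi_\alpha$. Since $\pi_0=1$, we have $\lambda\in[0,1]$. Also $\varpi_\alpha\le1-\lambda$ whenever $\pi_\alpha=-1$. Let $\varphi$ be a function on $\TT$, viewed as a multiplication operator.

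For a soft vertex, insert the identity
\begin{equation}\label{eq:ward}
G_1\big(\varphi\tau H^{\varepsilon_2}-H^{\varepsilon_1}\varphi\tau\big)G_2+(z_1-z_2)\,G_1\varphi\tau G_2=G_1\varphi\tau-\varphi\tau G_2 .
\end{equation}
The $(a,b)$ block of the bracket is the sum over $\alpha$ of \eqref{eq:ins} multiplied by
\begin{equation}\label{eq:coef}
\varphi_a-\pi_\alpha\ee^{-\ii qA_{ab}}\varphi_b .
\end{equation}
Integrate by parts. The direct pairings with $G_1$ and $G_2$ split off a trace with a single resolvent. We separate its constant part by replacing that resolvent with $m_1$ or $m_2$. The operator $\varphi\tau H^{\varepsilon_2}$ then contributes $-\sum_a\varphi_a[(m_2+m_1\lambda S_q)K](a)$. The operator $-H^{\varepsilon_1}\varphi\tau$ contributes $\sum_a\varphi_a[(m_1+m_2\lambda S_q)K](a)$. Since $z_1-z_2=\gamma(m_1-m_2)$, these combine with the second summand of \eqref{eq:ward} to give
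\[
(m_1-m_2)\sum_a\varphi_a\big[(1+\gamma-\lambda S_q)K\big](a).
\]
With $\varphi=\Theta(x,\cdot)$, this is $(m_1-m_2)K(x)$, and $|m_1-m_2|\ge c$.

The right side of \eqref{eq:ward} deletes a resolvent and merges the marked vertex with a neighbor in the loop. This gives (I). All remaining contributions are sums over $a,b$ of \eqref{eq:cut} times \eqref{eq:coef}. If $\pi_\alpha=-1$, they are of kind (III). If $\pi_\alpha=1$, exchanging $a$ and $b$ and using $q'+q''=q$ gives
\[
\sum_{a,b}s_{ab}\big(\varphi_a-\ee^{-\ii qA_{ab}}\varphi_b\big)\ee^{\ii q''A_{ab}}K'(a,b)
=\frac12\sum_{|a-b|=1}s_{ab}\big(\varphi_a-\ee^{-\ii qA_{ab}}\varphi_b\big)\Dp K'(a,b),
\]
which is of kind (II).

For a hard vertex, use instead $G_1\varphi\tau(H^{\varepsilon_2}-z_2)G_2=G_1\varphi\tau$. The constant parts now produce the operator
\[
-(z_2+m_2)-m_2\lambda S_q=m_2^{-1}(1-\lambda m_2^2S_q),
\]
and the rest is of kinds (I) and (III).

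For a short loop, start from $\av{\tau((H^\varepsilon-z_2)G)_{xx}}=\av\tau$. The direct pairing with $G$ gives a product of two traces with one resolvent each. The constants cancel because $1+z_2m_2+m_2^2=0$. The part linear in short loops gives the same operator as before, with $q=0$. The rest is of kind (III).

Finally, the rank changes as follows.
\begin{center}
\begin{tabular}{l|c}
Operation&Increase of the rank\\\hline
deleting a resolvent&at least $1$\\
splitting into two long loops&$1$\\
creating one more short loop&$2$\\
crossed pairing in a long / short loop&$2$ / $1$\\
joining two loops, of which $0$ / $1$ / $2$ are short&$3$ / $2$ / $1$
\end{tabular}
\end{center}
In every case it increases.
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:exp}}\label{app:exp}
\subsection{Preliminaries}
Let $\Psi(\eta)=\max_{x,y}\|G(E+\ii\eta)_{xy}\|$. It bounds the blocks of all four resolvents. In Steps 1 and 2 we work on a set of admissible parameters on which
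\begin{equation}\label{eq:hyp}
\Psi\prec N^{1/8},\qquad\av{\tau_\mu(G-m)_{xx}}\prec N^{-1/2}.
\end{equation}
A long loop is at most $\Psi^n$, and $n\le2(2n-3)$. Also $\Psi\le1/\eta\le N^{\mathfrak c}$ always. So \eqref{eq:hyp} implies $K=O(N^{1-h(K)/4})$ for every term $K$.

Fix $M\ge3\mathfrak c+3$ and put $h_0=4M+4$. Call a function \emph{negligible} if it is $\lesssim N^{-M}$ uniformly in its arguments. Terms of rank at least $h_0$ are negligible. Constants may now also depend on the combinatorial type of the term being expanded.

We use three elementary bounds, which hold uniformly in $\xi\in\TT$:
\begin{equation}\label{eq:sums}
\sum_o[o]^{-d}\lesssim1,\qquad\sum_o[o]^{1-d}[o-\xi]^{-1}\lesssim1,\qquad\sum_{p\in\ell}[p-\xi]^{-1}\lesssim1 .
\end{equation}
Here $\ell$ is any line parallel to a coordinate axis.

\subsection{Proof of the theorem}
\subsubsection*{Outline of the proof}
Expressions (I) and (III) in Lemma~\ref{lem:loop} have bounded total weight, up to logarithms. In (II), however, the kernel $\nabla\Theta$ is not summable. We proceed as follows.
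\begin{enumerate}
\item We show that every pair difference contains a second factor $\nabla\Theta$, attached to one of the other vertices.
\item The product of two such factors is summable, so every term has an expansion with polylogarithmic coefficients.
\item A bootstrap in $\eta$ proves \eqref{eq:hyp}.
\item We write the conductivity as a sum of double pair differences and identify its first two coefficients.
\end{enumerate}

\subsubsection*{Step 1}
Let $K$ have two marked vertices. Call the other vertices \emph{external}, and denote their positions by $x$. For a tuple $y=(y_1,\dots,y_n)$ of sites, put $r(y)=\max_i[y_i]$.

An \emph{exit expression at $a$} is a function of $x$ of the form
\begin{equation}\label{eq:exit}
\sum_yw(y)\,\nabla^e\Theta(a+y_1,x_l)\,K'(a+y;x),
\end{equation}
where $x_l$ is external and the gradient acts on the first argument. The kernel $w$ is independent of $N$ and $x$, and satisfies
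\begin{equation}\label{eq:norm}
\sum_y|w(y)|+\sup_\xi\sum_y\frac{|w(y)|\,r(y)}{[y_1-\xi]}\lesssim1 .
\end{equation}
In the term $K'$, the charge of $x_l$ is increased by that of $\Theta$, and the other external charges are unchanged. The rank of the expression is $h(K')$.

\begin{prop}\label{prop:pair}
Assume \eqref{eq:hyp}. Then $\Dp K(a,a+e;x)$ is the sum of a negligible function and finitely many exit expressions at $a$, all of rank greater than $h(K)$. The moduli $|w|$ of their kernels do not depend on $a$.
\end{prop}
\begin{IEEEproof}
For an isometry $\iota$ as in \eqref{eq:sym}, consider the operation
\begin{equation}\label{eq:op}
f(x)\longmapsto\ee^{-\ii\sum_iq_i\chi(x_i)}f(\iota x),
\end{equation}
where the $q_i$ are the external charges of $K$. It maps exit expressions to exit expressions. Indeed, apply \eqref{eq:sym} to $\Theta$ and $K'$. The phases that depend on $x$ cancel, so the kernel is only moved by $\iota^{-1}$ and multiplied by phases. Using translations, we may therefore take $a=0$. Write $b=e$.

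We use downward induction on the rank. The claim is trivial if $h(K)\ge h_0$. Assume it for all terms of rank greater than $h(K)$.

A \emph{local expression} is a function $\sum_yw(y)K'(y;x)$ in which the external charges are those of $K$, the kernel $w$ is independent of $N$ and $x$, and
\[
\sum_y|w(y)|\,r(y)\lesssim1 .
\]
We first reduce $\Dp K$ to exit and local expressions. We then eliminate the local ones.

\emph{Reduction.} By \eqref{eq:D}, $\Dp K$ is a difference of two gradients. Each acts on one marked vertex while the other marked vertex is at $0$. Apply Lemma~\ref{lem:loop} to the vertex being differentiated, and take the gradient of the result.

Kind (I) gives an exit expression if $x_l$ is external, and a local expression if $x_l$ is the other marked vertex. Kind (III) gives a local expression, by the last bound of Lemma~\ref{lem:prop}.

Kind (II) gives $\sum_o\nabla\nabla\Theta(0,o)\,\Dp K'(o,o+e')$. Apply the induction hypothesis to $\Dp K'$, counting the other marked vertex as external. Let $w'$ be one of the resulting kernels. By \eqref{eq:sums} and \eqref{eq:norm},
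\[
\sum_{o,y'}[o]^{-d}|w'(y')|\lesssim1,\qquad
\sup_\xi\sum_{o,y'}[o]^{-d}|w'(y')|\,\frac{[o]+r(y')}{[o+y_1'-\xi]}\lesssim1 .
\]
If the exit is at an external vertex of $K$, these bounds are \eqref{eq:norm} for the combined kernel. If it is at the other marked vertex, we absorb the factor $\nabla\Theta(o+y_1',0)\lesssim[o+y_1']^{-1}$ into the kernel. The second bound, with $\xi=0$, shows that the result is local.

Thus $\Dp K$ is a negligible function plus exit and local expressions, all of rank greater than $h(K)$.

\emph{Elimination.} Let $Rx=b-x$ be the reflection that exchanges $0$ and $b$. Its gauge function is $\chi(x)=A_{bx}$, which vanishes at $0$ and $b$. Also $A_{0b}=0$. Let $\mathsf R$ be the operation \eqref{eq:op} for $\iota=R$. By \eqref{eq:sym} and \eqref{eq:D}, we have $\mathsf R\,\Dp K=-\Dp K$, that is,
\[
\Dp K=\tfrac12(1-\mathsf R)\,\Dp K .
\]
Apply $\frac12(1-\mathsf R)$ to the current decomposition. Negligible functions and exit expressions keep their form. A local expression becomes
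\begin{equation}\label{eq:odd}
\frac12\sum_yw(y)\Big[K'(y;x)-\ee^{-\ii\sum_iq_i'\chi(y_i)}K'(Ry;x)\Big],
\end{equation}
where $q_i'$ is the charge of $y_i$.

Join $y_i$ to $Ry_i$ as follows. Take a shortest path $\mathsf p$ from $y_i$ to $0$ made of at most $d$ straight segments. Continue along the edge from $0$ to $b$, and then follow $R\mathsf p$ backwards. The sum of $A$ along $R\mathsf p$ exceeds the sum along $\mathsf p$ by $\chi(y_i)$. So the sum of $A$ along the whole path is exactly $-\chi(y_i)$.

Now move the vertices along these paths, one at a time. The bracket in \eqref{eq:odd} telescopes into gradients of $K'$, multiplied by phases independent of $x$. Each path has $O(r(y))$ points and stays within distance $O(r(y))$ of $0$.

Since $h(K')>h(K)$, the induction hypothesis applies to the gradient at each point $p$ of a path. We count all the other vertices as external. Let $\bar w$ be the sum of the moduli of the resulting kernels over the finitely many possible directions; it satisfies \eqref{eq:norm}. For fixed $y$ and any $\xi$, the third bound in \eqref{eq:sums} gives
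\begin{equation}\label{eq:path}
\sum_p\sum_{y'}\bar w(y')\lesssim r(y),\qquad
\sum_p\sum_{y'}\bar w(y')\,\frac{r(y)+r(y')}{[p+y_1'-\xi]}\lesssim r(y).
\end{equation}
Multiply by $|w(y)|$ and sum over $y$. An exit at an external vertex of $K$ then satisfies \eqref{eq:norm}. An exit at one of the vertices of $y$ gives a local expression. To see this, take $\xi$ in \eqref{eq:path} to be the position of that vertex, which stays fixed while $p$ runs along the path. The negligible parts remain negligible, because $\sum_y|w(y)|r(y)\lesssim1$.

Each local expression has now been replaced by exit and local expressions of strictly greater rank. After finitely many repetitions, all local expressions have rank at least $h_0$ and are negligible.
\end{IEEEproof}

\subsubsection*{Step 2}
Call a linear combination of values of finitely many terms \emph{tame} if its coefficients are independent of $N$ and their absolute values have sum $\lesssim1$.

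\begin{prop}\label{prop:term}
Assume \eqref{eq:hyp}. Every term has a finite expansion
\[
K=\sum_{j\ge0}c_jN^{-j}+\text{error},\qquad c_j\lesssim1,\qquad\text{error}\lesssim LN^{-M},
\]
uniformly in the positions. The $c_j$ do not depend on $N$.
\end{prop}
\begin{IEEEproof}
If $K$ contains a loop, apply Lemma~\ref{lem:loop} at any vertex. Kinds (I) and (III) are tame by Lemma~\ref{lem:prop}. In kind (II), insert Proposition~\ref{prop:pair}. The negligible part contributes $\lesssim LN^{-M}$. An exit expression contributes coefficients of total size
\[
\lesssim\sum_y|w(y)|\sum_a[x-a]^{1-d}[a+y_1-x_l]^{1-d}\lesssim1 .
\]
So, up to the stated error, $K$ is a tame combination of terms of greater rank. Iterate until each term either has rank at least $h_0$ or contains no loop. A term without loops equals $N^{-j}$.
\end{IEEEproof}

\subsubsection*{Step 3}
We prove by induction on $n$ that
\begin{equation}\label{eq:boot}
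\Psi(\eta)\prec1\qquad\text{for }\eta\ge\max(N^{-n/10},1/L).
\end{equation}
For $\eta\ge1$ this is trivial.

Let $\eta\le\eta_0$, and let $G$ and $G_0$ be the corresponding resolvents. Then
\[
G-G_0=-\ii(\eta_0-\eta)\,G_0(H-z_0)G\,G_0,\qquad\|(H-z_0)G\|\le\eta_0/\eta ,
\]
where $z_0=E+\ii\eta_0$. The identity $G_0G_0^*=G_0^*G_0=\im G_0/\eta_0$ bounds $\|\Pi_xG_0\|^2$ and $\|G_0\Pi_y\|^2$ by $\Psi(\eta_0)/\eta_0$. Therefore
\[
\Psi(\eta)\le(1+\eta_0/\eta)\,\Psi(\eta_0).
\]

If \eqref{eq:boot} holds for $n$, it follows that $\Psi\prec N^{1/10}$ on the range of $\eta$ for $n+1$. By Lemma~\ref{lem:short} in Appendix~\ref{app:add}, \eqref{eq:hyp} holds on the admissible part of that range. Proposition~\ref{prop:term} then gives, for every fixed $p$,
\[
\E\|G_{xy}\|^{2p}\le2N\,\E\av{(G_{xy}(G^*)_{yx})^p}\lesssim N .
\]
Markov's inequality and a union bound over $x,y$ prove \eqref{eq:boot} for $n+1$. After $\lceil10\mathfrak c\rceil$ steps, we obtain \eqref{eq:hyp} for all admissible parameters.

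\subsubsection*{Step 4}
Put $G_j=G(z_j)$ and $k(z_1,z_2)=L^{-d}\,\E\Tr(JG_1JG_2)$. Then
\begin{equation}\label{eq:sk}
\E\sigma=\frac1{2\pi}\re\big[k(z,\bar z)-k(z,z)\big]
\end{equation}
and
\[
\frac k{2N}=-\frac1{L^d}\sum_{a,b,a',b'}v_{ab}v_{a'b'}\,\E\av{H_{ab}(G_1)_{ba'}H_{a'b'}(G_2)_{b'a}} .
\]
Integrate both displayed blocks of $H$ by parts. They can be paired with each other only if the two edges coincide, and this gives a tame combination.

Otherwise each block is paired with a resolvent. By \eqref{eq:cut}, each is replaced by two vertices of total charge zero, with the phase given there. Since $v$ is antisymmetric, these contributions form a finite combination of sums
\begin{equation}\label{eq:DD}
\frac1{L^d}\sum_a\sum_{a'}\Dp\Dp'K(a,a+e_1;a',a'+e_1).
\end{equation}
Here $\Dp$ acts on the first pair of vertices and $\Dp'$ on the second.

Fix $a$ and put $b=a+e_1$. Apply Proposition~\ref{prop:pair} to $\Dp'K$, with the first pair external. Consider an exit at the first vertex of that pair. Write $\vartheta(\cdot)=\nabla\Theta(a'+y_1,\cdot)$, and let $q$ be the charge of $\Theta$. Directly from \eqref{eq:D},
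\[
\Dp(\vartheta K')(a,b)=\vartheta(a)\,\Dp K'(a,b)+\big(\vartheta(a)-\ee^{-\ii qA_{ab}}\vartheta(b)\big)\,\ee^{\ii(q'+q)A_{ab}}K'(b,a),
\]
where $q'$ is the original charge of that vertex. An exit at the second vertex is handled in the same way, since exchanging the two marked vertices only changes the sign of $\Dp$.

The second summand contains a mixed second difference of $\Theta$, which is $\lesssim[a'+y_1-a]^{-d}$. It is summable over $a'$. In the first summand, apply Proposition~\ref{prop:pair} to $\Dp K'$, with the vertices $a'+y$ external. The resulting coefficients have total size
\[
\lesssim\sum_{y,y'}|w(y)|\,|w'(y')|\sum_{a'}[a'+y_1-a]^{1-d}[a+y_1'-a'-y_l]^{1-d}\lesssim1 .
\]
Hence \eqref{eq:DD} is tame, up to an error $\lesssim L^dN^{-M}$. By Proposition~\ref{prop:term} and the choice of $M$,
\begin{equation}\label{eq:kexp}
k-Nc_0-c_1\lesssim1/N ,
\end{equation}
where $c_0$ and $c_1$ do not depend on $N$.

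For fixed $L,\eta,B,\kso,\ks$, the bound \eqref{eq:kexp} holds for all $N$ with $N^{\mathfrak c}\ge L$. We may thus identify the coefficients by letting $N\to\infty$ with the other parameters fixed. Proposition~\ref{prop:coef} in Appendix~\ref{app:add} gives $c_0=4Dm_1m_2$ and $c_1=k_1(z_1,z_2)$. Together with \eqref{eq:sk}, this proves the first bound in \eqref{eq:exp}. The second is Lemma~\ref{lem:var}. \hfill\IEEEQED

\section{Additional random matrix results}\label{app:add}
\subsection{Auxiliary results}
The next lemma follows the usual moment and continuity argument for self-consistent equations; see, e.g., \cite{HKR}.

\begin{lemma}[Short loops]\label{lem:short}
Let $L\le N^{\mathfrak c}$ and $\eta_1\ge1/L$. If $\Psi(\eta)\prec N^{1/10}$ for all $\eta\ge\eta_1$, then $\av{\tau_\mu(G-m)_{xx}}\prec N^{-4/5}$ for $\eta_1\le\eta\le1$.
\end{lemma}
\begin{IEEEproof}
Let $\eta\le\eta_*$, where $\eta_*$ is a large constant. Put
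\[
\Delta=\Delta_\mu(x)=\av{\tau_\mu(HG)_{xx}}+\sum_ys_{xy}\av{\tau_\mu\Lambda(G_{yy})G_{xx}} .
\]
Since $HG=1+zG$, this is a quadratic polynomial with bounded coefficients in the variables $\av{\tau_\nu G_{yy}}$, $|y-x|\le1$.

In $\E[\Delta\cdot\Delta^{p-1}\bar\Delta^p]$, integrate the explicit factor $H$ by parts. The direct pairing within its own trace cancels the second summand of $\Delta$. The crossed pairing and the pairings with other traces give
\[
\E|\Delta|^{2p}\le C_p\,\E\Big[\frac{(1+\Psi)^2}N|\Delta|^{2p-1}+\frac{(1+\Psi)^4}{N^2}|\Delta|^{2p-2}\Big].
\]
By H\"older's inequality, $\Delta\prec N^{-4/5}$. The Lipschitz constant of $\Delta$ in $\eta$ is polynomial in $N$. A union bound over a grid therefore makes this estimate simultaneous in $x$, $\mu$, and $\eta\in[\eta_1,\eta_*]$.

Let $\delta_\mu(x)=\av{\tau_\mu(G-m)_{xx}}$. Expanding $\Delta$ gives
\[
(1-\theta_\mu m^2S_0)\,\delta_\mu=-m\Delta_\mu+O(\|\delta\|_\infty^2).
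\]
By \eqref{eq:hard}, $\|\delta\|_\infty\le C_1(\|\Delta\|_\infty+\|\delta\|_\infty^2)$, with $C_1$ independent of $\eta_*$. At $\eta=\eta_*$ we have $\|\delta\|_\infty\le2/\eta_*<1/(2C_1)$. By continuity in $\eta$, the bound $\|\delta\|_\infty\le2C_1\|\Delta\|_\infty$ then holds down to $\eta_1$, on the event that $\Delta$ is uniformly small.
\end{IEEEproof}

\begin{lemma}[Self-averaging]\label{lem:var}
For $\eta\le1$, we have $\Var\sigma\le CL^{-d}\eta^{-6}$.
\end{lemma}
\begin{IEEEproof}
Write $J=\sum_i\mathsf g_iJ_i$ with independent standard Gaussian $\mathsf g_i$ and Hermitian $J_i$. By \eqref{eq:covH} and $v_{xx}=0$, we have $\sum_iJ_i^2=\E J^2=2D$. Wick's formula and the inequality $|\Tr(J_iJ_lJ_iJ_l)|\le\Tr(J_i^2J_l^2)$ give $\E\Tr J^4\le CNL^d$.

The differential of $L^d\sigma$ is a sum of a bounded number of expressions $\Tr(Y\,dJ)$ and $\Tr(Y'dH)$, with
\[
\|Y\|_2\le C\eta^{-2}\|J\|_2,\qquad\|Y'\|_2^2\le C\eta^{-6}\Tr J^4 .
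\]
The claim follows from \eqref{eq:poinc}.
\end{IEEEproof}

\subsection{The first two coefficients}
\begin{prop}\label{prop:coef}
If all other parameters are fixed and $N\to\infty$, then
\[
k(z_1,z_2)=4DNm_1m_2+k_1(z_1,z_2)+O(1/N).
\]
\end{prop}
\begin{IEEEproof}
In this proof, constants may depend on $L$ and $\eta$. In particular, all moments of $\|J\|$ are bounded.

Let $Y$ be a diagonal block of a product of resolvents, their images under the maps $[\nu]$, site projections, and factors $J$. By \eqref{eq:poinc}, $\Var\av{\tau_\mu Y}=O(N^{-2})$. Conjugation by a Pauli matrix preserves the law of $H$ and commutes with the maps $[\nu]$. So $\E\av{\tau_\mu Y}=0$ for $\mu\ne0$. For two such blocks,
\begin{equation}\label{eq:fact}
\E\av{\Lambda(Y)Y'}=\E\av Y\,\E\av{Y'}+O(N^{-2}),\qquad
\E\av{\Lambda_\nu(Y)Y'}=\lambda_\nu\E\av Y\,\E\av{Y'}+O(N^{-2}).
\end{equation}
Define
\[
g_j=\E\av{(G_j)_{xx}},\qquad(P^\nu_{jl})_{xy}=\E\av{(G_j)_{xy}(G_l^{[\nu]})_{yx}} .
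\]
By \eqref{eq:sym}, $g_j$ does not depend on $x$. Applying $[\nu]$ under the trace gives $P^\nu_{jl}=P^\nu_{lj}$.

\emph{One resolvent.} Integrating $\E\av{(HG_j)_{xx}}$ by parts and averaging over $x$ gives
\begin{equation}\label{eq:g}
(g_j-m_j)(g_j-1/m_j)=1+z_jg_j+g_j^2=-\frac1{2N}\sum_\nu\epsilon_\nu\lambda_\nu\tr(S_2P^\nu_{jj})+O(N^{-2}).
\end{equation}
The numbers $g_j$ and $1/m_j$ lie in opposite half-planes, so $g_j=m_j+O(1/N)$.

\emph{Two resolvents.} Let $Y=G_j\Pi_yG_l^{[\nu]}$, so that $(P^\nu_{jl})_{xy}=\E\av{Y_{xx}}$. By Lemma~\ref{lem:cov} and \eqref{eq:fact},
\[
-\E\av{(HY)_{xx}}=g_j(P^\nu_{jl})_{xy}+\lambda_\nu g_l(S_2P^\nu_{jl})_{xy}+O(1/N).
\]
Combining this with $G_j=m_j-m_j(H+m_j)G_j$ gives $P^\nu_{jl}=m_jm_l(1+\lambda_\nu S_2P^\nu_{jl})+O(1/N)$. Hence $P^\nu_{jl}=\Cc^\nu_{jl}+O(1/N)$, and \eqref{eq:g} yields
\begin{equation}\label{eq:g1}
g_j=m_j+\frac{m_j}{2N(1-m_j^2)}\sum_\nu\epsilon_\nu\lambda_\nu\tr(S_2\Cc^\nu_{jj})+O(N^{-2}).
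\end{equation}

\emph{The current correlation.} Let $Q=G_1JG_2$. Integrating the first $J$ by parts gives
\[
L^dk=\E\Tr(\tilde JG_1\tilde JG_2)-\E\Tr(\tilde JG_1\tilde HQ)-\E\Tr(\tilde JQ\tilde HG_2).
\]
We have $\sum_yv_{xy}^2s_{xy}=2D$. By \eqref{eq:covH} and \eqref{eq:fact}, the first summand divided by $L^d$ equals
\[
4DNg_1g_2-\sum_\nu\epsilon_\nu\lambda_\nu\tr(UP^\nu_{12})+O(1/N).
\]
In the other two summands, the direct pairings factorize by \eqref{eq:fact} and contain the factor $\sum_yv_{xy}s_{xy}g_j=0$. They contribute $O(1/N)$. The crossed pairings contribute $-\sum_\nu\epsilon_\nu\lambda_\nu(\mathcal T_1^\nu+\mathcal T_2^\nu)$ to $k$, where
\[
\mathcal T_j^\nu=\frac1{2NL^d}\sum_{x,y}V_{xy}\,\E\Tr\big(JG_2\Pi_xG_j^{[\nu]}\Pi_yG_1\big).
\]

Integrate the remaining $J$ by parts. The derivatives of $G_1$ and $G_2$ contribute $O(1/N)$, since their direct pairings vanish to this order as above and their crossed pairings carry a factor $1/N$. The derivative of $G_j^{[\nu]}$ is evaluated with \eqref{eq:covHT} and \eqref{eq:fact}:
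\[
\mathcal T_j^\nu=-\frac{\lambda_\nu}{L^d}\sum_{x,y,a,b}V_{xy}(P^\nu_{1j})_{ya}V_{ab}(P^\nu_{2j})_{bx}+O(1/N)
=-\lambda_\nu\tr(V\Cc^\nu_{12}V\Cc^\nu_{jj})+O(1/N).
\]
Collecting these contributions and inserting \eqref{eq:g1} into $4DNg_1g_2$ gives \eqref{eq:k1}.
\end{IEEEproof}

\end{document}
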